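\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\E}{\mathbb E}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\CT}{\operatorname{CT}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{NNTheorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem*{Example}{Example}

\title[Masur--Veech volumes and numbers of cylinders]
{Masur--Veech volumes and numbers of cylinders for all genera and all numbers of poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

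\begin{document}

\begin{abstract}
Delecroix, Goujard, Zograf and Zorich wrote the Masur--Veech volume of $\cQ_{g,n}$ as a sum over stable graphs, whose edges are the horizontal cylinders of square-tiled surfaces. We give weight $t$ to each edge and evaluate this sum for all $n$ at once. In each genus the answer is a finite expression in the resolvent of one explicit integral operator.

For $0<t<2$ we deduce the asymptotics of the weighted volume along every sequence with $2g+n\to\infty$. In fixed genus the exponents vary with $t$ and coincide with those of the dense $O(t)$ loop model. We obtain the asymptotic contribution of $k$-cylinder surfaces to the volume, and a local limit theorem for the number of components of a random multicurve, with no relation imposed between $g$ and $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of main theorems}

\subsection{The sum over stable graphs}
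Let $\cQ_{g,n}$ be the moduli space of quadratic differentials of genus $g$ with $n$ labeled simple poles. Let $\cG_{g,n}$ be the set of stable graphs of genus $g$ with $n$ labeled legs. A square-tiled surface determines such a graph, with one edge for each maximal horizontal cylinder. A vertex $i$ has genus $g_i$ and valency $n_i$, and we put $\chi_i=2g_i-2+n_i$.

For power series $f_1,\dots,f_N$ in a variable $v$ define
\[
\langle f_1,\dots,f_N\rangle_g=\sum_{\boldsymbol d}\langle\tau_{d_1}\cdots\tau_{d_N}\rangle_g\prod_i f_i^{(d_i)}(0),
\]
where $\langle\tau_{d_1}\cdots\tau_{d_N}\rangle_g$ are the intersection numbers of $\psi$-classes; unstable ones are zero. Let $j_b(v)=\sum_d(b^2v/2)^d/d!^2=I_0(b\sqrt{2v})$. Give a length $b_e$ to each edge and length $0$ to each leg, and put
\begin{equation}\label{eq:W}
W(\Gamma)=\frac1{|\Aut\Gamma|}\int\prod_i\langle j_{\boldsymbol b_i}\rangle_{g_i}\prod_e\frac{b_e\,db_e}{e^{b_e}-1}.
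\end{equation}
The bracket at the vertex $i$ contains one $j_b$ for each half-edge at $i$. It equals $2^{\chi_i-1}$ times the Kontsevich polynomial.

\begin{NNTheorem}[\cite{DGZZ1}]
For $2g+n\ge4$ one has $\Vol\cQ_{g,n}=\sum_{\Gamma\in\cG_{g,n}}\Vol(\Gamma)$, where square-tiled surfaces of type $\Gamma$ contribute
\[
\Vol(\Gamma)=\frac{2^{4g-2+n}(4g-4+n)!}{(6g-7+2n)!}\,W(\Gamma).
\]
\end{NNTheorem}

We use the integral form of this formula, as in \cite{ABC}. By \cite{DGZZ1}, the ratio $\Vol(\Gamma)/\Vol\cQ_{g,n}$ is also Mirzakhani's frequency of integral multicurves with dual graph $\Gamma$. To retain the number of cylinders we set
\[
V_{g,n}(t)=\sum_{\Gamma\in\cG_{g,n}}t^{|E(\Gamma)|}W(\Gamma)=\sum_kV_{g,n,k}\,t^k,
\qquad F_g(x)=\sum_nV_{g,n}(t)\frac{x^n}{n!}.
\]
Up to the factor in the theorem, $V_{g,n,k}$ is the contribution of $k$-cylinder surfaces.

The total volume, which is the case $t=1$, is well studied. It is explicit in genus zero \cite{AEZ}. It is a sum of Hodge integrals \cite{CMS} and satisfies fast recursions \cite{Kaz,YZZ}. Its asymptotics are known for fixed $g$ \cite{CMS}, for $20n\le\log g$ \cite{Agg}, and for $n=O(g^{1/3})$ \cite{MP}. For other strata see \cite{DGY,MP,RZ}. Less is known about the distribution of the volume among the values of $k$. It was determined in \cite{DGZZ2} for $n=0$ and $g\to\infty$, and one-cylinder contributions with many poles were computed in \cite{DGZZ3}. We treat all $(g,n)$.

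\subsection{Formula for all numbers of poles}
For $0\le u<\frac18$ let $T_u$ be the operator on $L^2(0,u)$ with kernel
\[
k(v,v')=\int_0^\infty j_b(v)j_b(v')\frac{b\,db}{e^b-1}.
\]
We shall see that $\|T_u\|\le\frac12$. For $|t|<2$ its resolvent kernel is
\[
R_u(v,v')=\sum_{j\ge1}t^j\int_{[0,u]^{j-1}}k(v,w_1)k(w_1,w_2)\cdots k(w_{j-1},v')\,dw .
\]
For $0<t<2$ define
\begin{gather*}
\Phi(u)=1+\int_0^uR_u(u,w)\,dw,\qquad m(u)=\int_0^u\Phi(w)^2dw,\qquad D(u)=\frac{m(u)}{u\Phi(u)},\\
x(u)=\int_0^u\frac{D(w)}{\Phi(w)}\,dw,\qquad h_u(v)=x(u)-v+\int_0^uR_u(v,w)\big(x(u)-w\big)\,dw .
\end{gather*}
The function $x(u)$ increases from $0$ to a finite limit $x_c=x_c(t)$. We use it to pass freely between the variables $x$ and $u$.

\begin{Theorem}\label{th:exact}
Let $0<t<2$, $0\le u<\frac18$ and $x=x(u)$. Then
\[
F_0''(x)=m(u),\qquad F_1(x)=-\tfrac1{24}\log D(u)-\tfrac12\log\det(1-tT_u).
\]
For $g\ge2$ the series $F_g(x)$ is the following finite sum over graphs without legs:
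\begin{multline}\label{eq:exact}
F_g(x)=\sum_{G\in\cG_{g,0}}\frac1{|\Aut G|}\sum_{\boldsymbol d}\ \prod_{e}R_u^{(d_{e^+},d_{e^-})}(u,u)\\
\times\prod_i\ \sum_{l\ge0}\ \sum_{\ell_1,\dots,\ell_l\ge2}
\frac{\langle\tau_{\boldsymbol d_i}\tau_{\ell_1}\cdots\tau_{\ell_l}\rangle_{g_i}}{l!\,D(u)^{\chi_i+l}}\prod_{j=1}^lh_u^{(\ell_j)}(u).
\end{multline}
Here $\boldsymbol d$ assigns a nonnegative integer to each half-edge, $e^\pm$ are the halves of $e$, and $\boldsymbol d_i$ lists the integers at the vertex $i$. Superscripts denote derivatives in $v,v'$.
\end{Theorem}

At $x=0$ this is the formula of \cite{DGZZ1} for $n=0$.

\begin{Example}
From $k=\zeta(2)+3\zeta(4)(v+v')+\cdots$ one gets $u=x+\frac12\zeta(2)tx^2+\cdots$ and $D=1-\frac32\zeta(4)tx^2+\cdots$. Hence $V_{1,2}(t)=\frac{25}8\zeta(4)t+\zeta(2)^2t^2$. Multiplying by $\frac{16}3$ gives the one- and two-cylinder contributions $\frac5{27}\pi^4$ and $\frac4{27}\pi^4$ listed in \cite{DGZZ1}.
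\end{Example}

\subsection{Fixed genus and many poles}
From now on $t$ ranges over a compact subset of $(0,2)$, and all estimates are uniform in $t$. Put
\[
\kappa=\kappa(t)=\frac1\pi\arcsin\frac t2,\qquad \beta(t)=\frac{3+2\kappa}{1+2\kappa}.
\]

\begin{Theorem}\label{th:fixed}
The function $x_c(t)$ is analytic. For each $g\ge0$ there is a positive continuous function $c_g(t)$ such that
\[
V_{g,n}(t)\sim c_g(t)\,n!\,x_c(t)^{-n}\,n^{(g-1)\beta(t)-1}\qquad\text{as }n\to\infty .
\]
\end{Theorem}

One has $\beta(1)=\frac52$, and $x_c(1)=\pi^{-2}$ by \cite{AEZ}. Thus for $t=1$ we recover the growth $n^{g/2}(\pi^2/2)^n$ of the volume found in \cite{CMS}.

\begin{Corollary}\label{cor:nest}
Let $d_n$ be the number of components separating the first two punctures in a random multicurve on the sphere with $n$ punctures. Then $\E\,s^{d_n}\sim C(s)\,n^{\frac32\kappa(s)-\frac14}$ locally uniformly in $s\in(0,2)$, with $C$ positive and continuous. In particular $d_n$ is asymptotically normal with mean $\frac{\sqrt3}{2\pi}\log n$ and variance $\frac2{\pi\sqrt3}\log n$.
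\end{Corollary}

\begin{Remark}
The number $2-\beta(t)$ is the string exponent of the dense $O(t)$ loop model on random maps \cite{Kos}. Corollary~\ref{cor:nest} matches the nesting statistics of the dense $O(1)$ model \cite{BBD}. Our proofs do not use that model.
\end{Remark}

\subsection{Large genus and any number of poles}
Write $\delta=\frac18-u$ and $X=2g-2$. Define
\begin{gather*}
A=-2\int_u^{1/8}\frac{h_u(v)\,dv}{\sqrt{1/4-2v}},\qquad
\alpha=-\frac{2\delta}A\int_u^{1/8}\frac{h_u'(v)\,dv}{\sqrt{1/4-2v}},\\
\Theta(w,v)=\int_0^1\frac{R_w\big(w,w+\lambda(v-w)\big)}{\sqrt{1-\lambda}}\,d\lambda,\\
B=\alpha^{t/2-1}(4\delta)^{-t/2}\exp\int_0^u\Big((\tfrac18-w)\,\Theta(w,\tfrac18)^2-2\,\Theta(w,\tfrac18)\Big)dw .
\end{gather*}
We regard these as functions of $x$, and put $\Lambda=-\log A$ and $\Lambda_j=(x\partial_x)^j\Lambda$.

\begin{Theorem}\label{th:large}
The functions $A$ and $B$ are positive, and $\Lambda_1$ is an increasing bijection from $[0,x_c)$ to $[0,\infty)$. Let $x$ solve $\Lambda_1(x)=n/X$. Then as $g\to\infty$, uniformly over all $n\ge0$,
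\[
V_{g,n}(t)\sim\frac{\Gamma(X)\,X^{t/2-1}}{4\pi\,\Gamma(t/2)}\cdot\frac{B(x)}{A(x)^{X}}\cdot\Big(\frac n{ex}\Big)^n\sqrt{\frac{\Lambda_1(x)}{\Lambda_2(x)}} .
\]
For $n=0$ the last two factors are read as $1$.
\end{Theorem}

\begin{Example}
One has $A(0)=\frac1{12}$ and $B(0)=\frac23\,3^{t/2}$. For $n=0$ and $t=1$ the theorem gives $\Vol\cQ_g\sim\frac4\pi(\frac83)^{4g-4}$, conjectured in \cite{DGZZ1} and proved in \cite{Agg}. It also gives $V_{g,0}(t)/V_{g,0}(1)\sim(6g-6)^{(t-1)/2}\sqrt\pi/\Gamma(t/2)$, in agreement with \cite{DGZZ2}.
\end{Example}

\begin{Remark}
The external input for Theorem~\ref{th:large} is the uniform estimate of Guo, Yang and Zagier \cite{GYZ} recalled in Section~\ref{ss:corr}. The dominance of one-vertex graphs goes back to \cite{DGZZ1,Agg}. A formula of the same shape for Weil--Petersson volumes is proved in \cite{WLQ}. The Poisson normalization of the saddle point, and the use of a dilaton factor to bound Fourier integrals, both appear there.
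\end{Remark}

\subsection{Contribution of $k$-cylinder surfaces}
Put
\[
\mu(t)=-t\partial_t\log x_c(t),\qquad S(\nu,t)=\inf_{0<x<x_c(t)}\big(\Lambda(x)-\nu\log x\big).
\]
Every sequence with $2g+n\to\infty$ has a subsequence of one of the two kinds below.

\begin{Theorem}\label{th:llt}
If $g$ is fixed and $n\to\infty$, let $M=n\mu(t)$. If $g\to\infty$ and $n$ is arbitrary, let $M=X\,t\partial_tS(n/X,t)+\frac t2\log X$. In both cases put $\Sigma^2=t\partial_tM$. Then
\[
M\asymp\Sigma^2\asymp\frac{n^2}{g+n}+\log(g+1),
\]
and, uniformly in $k$,
\[
\frac{V_{g,n,k}\,t^k}{V_{g,n}(t)}=\frac1{\sqrt{2\pi}\,\Sigma}\Big(e^{-(k-M)^2/(2\Sigma^2)}+o(1)\Big).
\]
\end{Theorem}

For $t=1$ this is a local limit theorem for the number of cylinders of a random square-tiled surface, and equally for the number of components of a random multicurve. Choosing $t$ so that $M=k$ gives
\[
V_{g,n,k}\sim\frac{t^{-k}\,V_{g,n}(t)}{\sqrt{2\pi}\,\Sigma},
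\]
where $V_{g,n}(t)$ is given by Theorem~\ref{th:fixed} or Theorem~\ref{th:large}. This also covers values of $k$ that deviate from the mean by a constant factor.

\begin{Remark}
We do not treat $t\ge2$, where the resolvent is no longer uniformly bounded, nor the values of $k$ that correspond to such $t$. We have no closed form for $x_c(t)$ when $t\ne1$.
\end{Remark}

\subsection{Structure of the paper}
Section~\ref{s:exact} proves Theorem~\ref{th:exact}. Section~\ref{s:crit} studies the limit $u\to\frac18$ and proves Theorem~\ref{th:fixed} and Corollary~\ref{cor:nest}. Sections~\ref{s:large} and~\ref{s:llt} prove Theorems~\ref{th:large} and~\ref{th:llt}. The letters $c,C,\eta$ denote positive constants that may change from line to line.

\section{Proof of the formula for all numbers of poles}\label{s:exact}

\subsection{The integral operator}

\begin{Lemma}\label{lm:norm}
One has $0\le T_u\le\frac12$ for all $u<\frac18$.
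\end{Lemma}
\begin{proof}
Let $f\in C_c^\infty(0,u)$ be real and put $\hat f(z)=\int f(v)J_0(z\sqrt{2v})\,dv$. Then
\[
(f,T_uf)=\int_0^\infty\hat f(ib)^2\frac{b\,db}{e^b-1}\ge0,
\qquad \|f\|^2=\int_0^\infty z\hat f(z)^2dz,
\]
the latter by Plancherel's theorem for the Hankel transform. The entire function $z\hat f(z)^2$ is $O\big((1+|z|)^{-2}e^{2\sqrt{2u}\,|\operatorname{Im}z|}\big)$, and $2\sqrt{2u}<1$. So the Abel--Plana formula with step $2\pi$ applies and gives
\[
\|f\|^2-2(f,T_uf)=2\pi\sum_{j\ge1}2\pi j\,\hat f(2\pi j)^2\ge0.\qedhere
\]
\end{proof}

For a function $f$ put $f_u(v)=f(v)+\int_0^uR_u(v,w)f(w)\,dw$. This is the solution of $f_u(v)=f(v)+t\int_0^uk(v,w)f_u(w)\,dw$. Let $\phi_u$ and $\psi_u$ correspond to $f=1$ and $f=v$. Thus $\Phi(u)=\phi_u(u)$ and $h_u=x(u)\phi_u-\psi_u$. Put $\Psi(u)=\psi_u(u)$ and $\rho(u)=R_u(u,u)$.

The Taylor coefficients of $k$ are positive, and its series converges for $\sqrt{2|v|}+\sqrt{2|v'|}<1$. Hence $R$, $\phi$, $\psi$, $\Phi$ and $m/u$ are power series in $t,u,v,v'$ with nonnegative coefficients. By Lemma~\ref{lm:norm} they converge when
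\[
|t|<2,\qquad |u|<\tfrac18,\qquad |v|,|v'|\le\tfrac14-|u|,\qquad |v|+|v'|<\tfrac14 .
\]
In particular each is bounded by its value at the moduli of its arguments. We call this \emph{majorization}. Differentiating the series gives
\begin{equation}\label{eq:du}
\partial_uR_u(v,v')=R_u(v,u)R_u(u,v'),\qquad \partial_uf_u(v)=R_u(v,u)f_u(u).
\end{equation}
The next lemma follows the method of Gelfand--Levitan and Krein.

\begin{Lemma}\label{lm:ode}
One has $x(u)=\Psi(u)/\Phi(u)$, and
\begin{gather}
(u\Phi')'=(\rho+2u\rho')\,\Phi,\label{eq:ode}\\
h_u(u)=0,\qquad h_u'(u)=-D,\qquad\partial_uh_u(v)=x'(u)\phi_u(v),\label{eq:h}\\
\big(vh_u'(v)\big)'=uD\,R_u(v,u)-\phi_u(v).\label{eq:Lh}
\end{gather}
\end{Lemma}
\begin{proof}
Let $L=\partial_vv\partial_v$. Since $Lj_b=\frac{b^2}2j_b$, applying $L$ to either argument of $k$ gives the same result. Apply $L$ to the equation for $f_u$, integrate by parts, and solve for $Lf_u$:
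\begin{equation}\label{eq:green}
Lf_u(v)=(Lf)_u(v)+uR_u^{(0,1)}(v,u)f_u(u)-uR_u(v,u)f_u'(u).
\end{equation}
Put $y=f_u(u)$, $z=f_u'(u)$ and $R_1=R_u^{(1,0)}(u,u)=R_u^{(0,1)}(u,u)$. By \eqref{eq:du},
\[
y'=z+\rho y,\qquad z'=f_u''(u)+R_1y,\qquad\rho'=2R_1+\rho^2 .
\]
Eliminating $f_u''(u)$ by \eqref{eq:green} gives $(uy')'=(\rho+2u\rho')y+(Lf)_u(u)$.

For $f=1$ this is \eqref{eq:ode}. For $f=v$ we have $Lf=1$, so $\big(u(\Psi'\Phi-\Psi\Phi')\big)'=\Phi^2$. Hence $(\Psi/\Phi)'=m/(u\Phi^2)=x'$. This proves $x=\Psi/\Phi$ and $h_u(u)=0$. Now \eqref{eq:du} gives $\partial_uh_u=x'\phi_u$. Differentiating $h_u(u)=0$ gives $h_u'(u)=-x'\Phi=-D$. Finally, \eqref{eq:Lh} is \eqref{eq:green} for $f=x-v$.
\end{proof}

\subsection{Summation over trees and chains}
For a formal series $p(v)$ divisible by $x$ let
\[
\lla f_1,\dots,f_N\rra_g=\sum_{l\ge0}\frac1{l!}\langle f_1,\dots,f_N,\underbrace{p,\dots,p}_l\rangle_g ,
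\]
and let $u$ be the formal solution of $p(u)=u$. We use two classical facts \cite{IZ}.

First, the genus zero potential is $\frac12\int_0^u(p(v)-v)^2dv$. Differentiating in $p$ gives
\begin{equation}\label{eq:g0}
\lla f\rra_0=\int_0^u(p(v)-v)f(v)\,dv,\qquad\lla f_1,f_2\rra_0=\int_0^uf_1f_2\,dv .
\end{equation}

Second, suppose that $g\ge1$ or $N\ge3$. By the string equation, the double bracket is unchanged when $p(v)$ is replaced by $p(u+v)-u$ and each $f_i(v)$ by $f_i(u+v)$. The new series $p$ has no constant term, and the dilaton equation sums the insertions of $\tau_1$. For $\chi=2g-2+N>0$ this gives
\begin{equation}\label{eq:IZ}
\lla f_1,\dots,f_N\rra_g=\sum_{\boldsymbol d,\,l}\ \sum_{\ell_1,\dots,\ell_l\ge2}
\frac{\langle\tau_{\boldsymbol d}\tau_{\ell_1}\cdots\tau_{\ell_l}\rangle_g}{l!\,(1-p'(u))^{\chi+l}}\prod_if_i^{(d_i)}(u)\prod_jp^{(\ell_j)}(u).
\end{equation}
In genus one without insertions it gives $-\frac1{24}\log(1-p'(u))$.

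\begin{proof}[Proof of Theorem~\ref{th:exact}]
In \eqref{eq:W} a leg inserts $1$ into a bracket, and an edge inserts the kernel $k$ into two slots. Let $p$ be the total insertion made by a leg, or by an edge leading to a tree whose vertices have genus zero. Removing the root vertex of the tree gives
\begin{equation}\label{eq:p}
p(v)=x+t\int_0^\infty j_b(v)\,\lla j_b\rra_0\,\frac{b\,db}{e^b-1}.
\end{equation}
By \eqref{eq:g0}, $p(v)-v=x\phi_u(v)-\psi_u(v)$. By Lemma~\ref{lm:ode}, the condition $p(u)=u$ means $x=x(u)$. Therefore $p(v)-v=h_u(v)$ and $1-p'(u)=D$.

Let $g\ge2$ and $\Gamma\in\cG_{g,n}$. Erase the legs, repeatedly delete univalent vertices of genus zero, and then smooth the bivalent vertices of genus zero. The result is a graph $G\in\cG_{g,0}$, which we call the \emph{core}. Conversely, $\Gamma$ is recovered by subdividing the edges of $G$ and attaching legs and trees to all vertices. The attachments turn brackets into double brackets. By \eqref{eq:g0}, the sum over the subdivisions of an edge inserts $R_u$. Each tree and each subdividing vertex carries labeled legs, so the only symmetry factor left is $1/|\Aut G|$. Now \eqref{eq:IZ} gives \eqref{eq:exact}.

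For $g=1$ pruning leaves either one vertex of genus one or a cycle of length $j\ge1$. The cycle contributes $t^j\operatorname{tr}T_u^j/(2j)$. This gives $F_1$.

Finally, $F_0''$ counts trees with two distinguished legs. Summing along the path between them gives $\int_0^u\phi_u$. By \eqref{eq:du} this integral has derivative $\Phi^2$, so it equals $m(u)$.

These are identities of power series in $x$. Both sides have nonnegative coefficients, and the right sides are real analytic on $[0,x_c)$. By Pringsheim's theorem they hold on this interval. Finiteness of $x_c$ follows from $0<x'\le1$, since $\Phi$ increases.
\end{proof}

By \eqref{eq:p} and the same argument, the functions
\begin{equation}\label{eq:data}
u,\qquad 1-D,\qquad 1/D,\qquad h_u^{(\ell)}(u)\ \ (\ell\ge2),\qquad R_u^{(d,d')}(u,u)
\end{equation}
are power series in $x,t$ with nonnegative coefficients, convergent for $|x|<x_c(|t|)$. The coefficients of $x,x^2$ in $u$ and of $x^2,x^3$ in $1-D$ are positive.

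\section{Asymptotics in fixed genus}\label{s:crit}

\subsection{Scaling limit of the resolvent}
Let $T^0$ be the operator on $L^2(0,\infty)$ with kernel $1/(2\pi(2+\omega+\omega'))$. By Hilbert's inequality $\|T^0\|\le\frac12$. Put $f_a(\omega)=1/(2\pi(2-a+\omega))$ and
\[
\cR(a,a')=\frac t{2\pi(2-a-a')}+t^2\int_0^\infty f_a\cdot(1-tT^0)^{-1}f_{a'}\,d\omega .
\]
For $t>0$ all its Taylor coefficients in $a,a'$ are positive.

\begin{Proposition}\label{pr:crit}
The following hold as $\delta\downarrow0$, uniformly for $t$ in a complex neighborhood of our compact set and for complex $a,a'$ with $|a|+|a'|\le\frac74$.

\textup{(a)} $\delta R_u(u+\delta a,u+\delta a')=\cR(a,a')+O(\delta^\eta)$, and $\cR(0,0)=\frac12\kappa(1+\kappa)$.

\textup{(b)} There are holomorphic functions $C_i(t)$, positive for real $t$, such that
\[
\Phi\sim C_1\delta^{-\kappa},\qquad D\sim C_2\delta^{\kappa},\qquad x'\sim C_3\delta^{2\kappa},\qquad x_c-x\sim C_4\delta^{1+2\kappa}.
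\]
The function $x_c(t)$ is holomorphic.

\textup{(c)} $\phi_u(u+\delta a)=O(\delta^{-1/2})$ and $h_u'(u+\delta a)/D\to-1+\int_0^a\cR(\lambda,0)\,d\lambda$.
\end{Proposition}
\begin{proof}
(a) Write $v=\frac18-w$ and $v'=\frac18-w'$. Suppose that $w,w'$ are small and $|w|+|w'|\le C\Re(w+w')$. Use $I_0(z)=e^z(2\pi z)^{-1/2}(1+O(1/z))$ and $\sqrt{2v}=\frac12-2w+O(w^2)$ in the integral defining $k$. This gives
\begin{equation}\label{eq:k}
k(v,v')=\frac1{2\pi(w+w')}+O\big(|w+w'|^{-1/2}\big).
\end{equation}
In fact the error is logarithmic. In the remaining range used below $k$ is bounded, so \eqref{eq:k} holds there too.

Substitute $v=u-\delta\omega$ and extend functions by zero for $\omega>u/\delta$. Then $T_u$ becomes an operator $T^\delta$ on $L^2(0,\infty)$. With $f_a^\delta(\omega)=\delta k(u+\delta a,u-\delta\omega)$ we have
\[
\delta R_u(u+\delta a,u+\delta a')=t\delta k(u+\delta a,u+\delta a')+t^2\int f_a^\delta\cdot(1-tT^\delta)^{-1}f_{a'}^\delta\,d\omega .
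\]
Choose $\eta\in(0,\frac12)$ with $\sup|t|<2\cos\pi\eta$. By \eqref{eq:k}, for all $\omega,\omega'>0$,
\[
|f_a^\delta-f_a|\le C\delta^\eta(1+\omega)^{\eta-1},\qquad|T^\delta-T^0|(\omega,\omega')\le C\delta^\eta(2+\omega+\omega')^{\eta-1}.
\]
Beyond the cutoff these hold because $\delta(1+\omega)\ge\frac18$.

By Schur's test, $T^0$ has norm at most $1/(2\cos\pi\eta)$ on $L^2((1+\omega)^{2\eta}d\omega)$. So $f=(1-tT^0)^{-1}f_{a'}$ is bounded in that space. The kernel $(2+\omega+\omega')^{\eta-1}(1+\omega')^{-\eta}$ is homogeneous of degree $-1$ in $1+\omega,1+\omega'$, and is bounded on $L^2$ by the same test. Hence $\|(T^\delta-T^0)f\|=O(\delta^\eta)$. The resolvent identity and Lemma~\ref{lm:norm} now give the first claim.

To compute $\cR(0,0)$ we use Kac's argument \cite{Kac}. Put $1+\omega=e^\xi$. The coefficient of $t^j$ becomes an integral over walks of $j$ steps from $0$ to $0$ that stay positive in between. Each step has weight $1/(4\pi\cosh(\xi/2))$, whose Fourier transform is $1/(2\cosh\pi\lambda)$. For almost every closed walk, exactly one cyclic shift of its steps stays positive. Therefore
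\[
\cR(0,0)=\sum_{j\ge1}\frac{t^j}{2\pi j}\int_{\mathbb R}\frac{d\lambda}{(2\cosh\pi\lambda)^j}.
\]
With $t=2\sin\pi\kappa$, the derivative in $\kappa$ is
\[
\cos\pi\kappa\int_{\mathbb R}\frac{d\lambda}{2\cosh\pi\lambda-2\sin\pi\kappa}=\frac12+\kappa .
\]

(b) By (a), $\delta\rho=\cR(0,0)+O(\delta^\eta)$. By (a), Cauchy's estimate and $\rho'=2R_1+\rho^2$, the function $\delta^2\rho'$ converges at the same rate. Its limit must also be $\cR(0,0)$. In the variable $\xi=-\log\delta$, equation \eqref{eq:ode} becomes
\[
\Phi_{\xi\xi}+\big(1+O(e^{-\xi})\big)\Phi_\xi=\big(\kappa(1+\kappa)+O(e^{-\eta\xi})\big)\Phi .
\]
The perturbation is integrable. By Levinson's theorem \cite[Ch.~3, \S8]{CL}, there is a basis of solutions asymptotic to $e^{\kappa\xi}$ and $e^{-(1+\kappa)\xi}$. Thus $e^{-\kappa\xi}\Phi$ converges to some $C_1(t)$, uniformly in $t$. For real $t$ we have $\Phi\ge1$, so $C_1>0$.

After shrinking the neighborhood, $C_1\neq0$ and $\Phi$ has no zeros on $[0,\frac18)$. Since $\Re\kappa<\frac12$, the function $m$ has a finite limit. The other claims follow from the definitions.

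(c) We have $\|\phi_u\|_{L^2(0,u)}=O(1)$ by Lemma~\ref{lm:norm}, and $\|k(u+\delta a,\cdot)\|_{L^2(0,u)}=O(\delta^{-1/2})$ by \eqref{eq:k}. This bounds $\phi_u$. Integrating \eqref{eq:Lh} gives
\begin{equation}\label{eq:hint}
\frac{v\,h_u'(v)}{uD}=-1+\int_u^vR_u(w,u)\,dw-\frac1{uD}\int_u^v\phi_u(w)\,dw .
\end{equation}
At $v=u+\delta a$ the last term is $O(\delta^{1/2-\Re\kappa})$, which tends to zero.
\end{proof}

\subsection{Analytic continuation}
In the rest of this section $t$ is real.

\begin{Lemma}\label{lm:Delta}
For some $\eta>0$ the functions \eqref{eq:data} extend holomorphically to
\[
\Delta=\{\,|x|<x_c+\eta,\ \ |\arg(x_c-x)|<\tfrac\pi2+\eta\,\},
\]
with $|u|<\frac18$ there. As $x\to x_c$ in $\Delta$, the relations in Proposition~\textup{\ref{pr:crit}(b)} remain true, and
\[
\delta^{1+d+d'}R_u^{(d,d')}(u,u)\to\cR^{(d,d')}(0,0),\qquad\delta^{\ell-1}h_u^{(\ell)}(u)/D\to\cR^{(\ell-2,0)}(0,0).
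\]
\end{Lemma}
\begin{proof}
Let $\delta=\delta_0\zeta$, with $\delta_0\downarrow0$ and $\zeta$ in a compact subset of $\Re\zeta>0$. Then $|u|\le\frac18-c\delta_0$. By majorization, $\delta_0^\kappa\Phi$, $\delta_0R_u(u+\delta_0a,u+\delta_0a')$ and $\delta_0^{1/2}\phi_u(u+\delta_0a)$ are bounded for small $a,a'$. The first two converge for real $\zeta$. By Vitali's theorem their asymptotics hold in every sector $|\arg\delta|\le\frac\pi2-\eta$. Those of $D$, $x'$, $x$ and $h$ follow from the definitions and \eqref{eq:hint}.

In such a sector, $(x_c-x)^{1/(1+2\kappa)}$ has derivative in $\delta$ tending to a positive constant. It is therefore invertible near $0$, and its image contains a slightly smaller sector. Since $1+2\kappa>1$, this continues $u(x)$ to the part of $\Delta$ near $x_c$.

Now let $|x|=x_c$ and $x\ne x_c$. The series $u$ and $1-D$ have nonnegative coefficients, have two consecutive positive coefficients, and equal $\frac18$ and $1$ at $x_c$. Hence $|u(x)|<\frac18$ and $D(x)\neq0$. The equation $x\Phi(u)-\Psi(u)=0$ has $u$-derivative $-D$ at $u=u(x)$. The implicit function theorem continues $u$ past $x$, and with it the other functions. Compactness completes the proof. All steps are uniform in $t$.
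\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fixed}]
Let $g\ge2$. In a nonzero term of \eqref{eq:exact}, the dimension constraints give $\sum d+\sum(\ell_j-1)=3g-3-|E(G)|$. By Lemma~\ref{lm:Delta}, every such term is asymptotic to a positive multiple of $D^{2-2g}\delta^{3-3g}$. Hence, as $x\to x_c$ in $\Delta$,
\[
F_g\sim C\,(x_c-x)^{-(g-1)\beta}.
\]
In the remaining genera we use $du/dx=\Phi/D$ and $-\partial_u\log\det(1-tT_u)=\rho$:
\[
F_0'''=\frac{\Phi^3}D\sim C\,(x_c-x)^{\beta-3},\qquad
F_1'\sim\frac{\kappa/24+\kappa(1+\kappa)/4}{1+2\kappa}\cdot\frac1{x_c-x}.
\]
All constants are positive and continuous in $t$, and $\beta<3$. The transfer theorem \cite[Theorem~VI.3]{FS} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nest}]
Give weight $s$ to the edges on the path between two distinguished legs, and weight $1$ to all other edges. Summing along the path as before,
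\[
\sum_nV_{0,n+2}(1)\,\E s^{d_{n+2}}\,\frac{x^n}{n!}=m_s(u(x)).
\]
Here $u(x)$ is taken at $t=1$, and the index $s$ means that $t$ is replaced by $s$. The derivative $\Phi_s(u)^2\,du/dx$ is holomorphic in $\Delta$. Since $\kappa(1)=\frac16$, it is asymptotic to a positive multiple of $(x_c-x)^{-\frac32\kappa(s)-\frac14}$. The transfer theorem gives $\E s^{d_n}$. Taking $\log s=z/\sqrt{\log n}$ gives the normal limit.
\end{proof}

\section{Asymptotics in large genus}\label{s:large}

\subsection{Uniform estimates for correlators}\label{ss:corr}
For $\sum d_i=3g-3+N$ put $Y=2g-2+N$, and define $C(\boldsymbol d)$ by
\[
\langle\tau_{d_1}\cdots\tau_{d_N}\rangle_g=C(\boldsymbol d)\,\frac{3^Y\,\Gamma(Y)}{4^g\prod_i(2d_i+1)!!}.
\]

\begin{NNTheorem}[\cite{GYZ}]
If all $d_i\ge2$, then $C(\boldsymbol d)=\frac1\pi+O(1/g)$, uniformly in $N$ and $\boldsymbol d$.
\end{NNTheorem}

We need the following consequence, where $z$ is the number of zeros in $\boldsymbol d$:
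\begin{equation}\label{eq:C}
C(\boldsymbol d)\le C_0\ \text{ for all }\boldsymbol d,\qquad C(\boldsymbol d)=\tfrac1\pi+O\big((1+z^2)/g\big)\ \text{ for }g\ge2 .
\end{equation}
Indeed, by the dilaton equation, deleting an entry $1$ does not change $C$. Once these entries are deleted, the string equation writes $C(\boldsymbol d)$ as a positive combination of values with $z-1$ zeros and the same genus. The total weight is $(3Y-z)/(3Y-3)$. It is at most $1$ for $z\ge3$, at most $\frac53$ always, and equals $1+O(z/g)$. The process ends at $(0,0,0)$, at $(1)$, or at a vector with all entries at least $2$. This proves \eqref{eq:C}.

Consider the transform
\[
Jf(y)=\int_u^{u+\delta y}\frac{f(w)\,dw}{\sqrt{2(u+\delta y-w)}}=\sum_{d\ge0}f^{(d)}(u)\frac{(2\delta y)^{d+1/2}}{(2d+1)!!}.
\]
Put $\cA(y)=-2Jh_u(y)$ and $Q(y,y')=4(J\otimes J)R_u$. Then $\cA(1)=A$ and $\cA'(1)=\alpha A$. For real $u,t$, the series $Q$ has nonnegative coefficients, and $\cA$ is $\frac23D(2\delta y)^{3/2}$ minus a series with nonnegative coefficients.

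Write $\CT$ for the constant term in $y$. The dimension constraint is $\sum(d_i+\frac12)=\frac32Y$, so
\[
\langle\tau_{d_1}\cdots\tau_{d_N}\rangle_g=\frac{C(\boldsymbol d)}4\,\Gamma(Y)\,\CT\Big[\Big(\tfrac23(2\delta y)^{3/2}\Big)^{-Y}\prod_i\frac{2(2\delta y)^{d_i+1/2}}{(2d_i+1)!!}\Big].
\]
Replace every $C(\boldsymbol d)$ by $1$ in \eqref{eq:exact}, and sum over $l$ by the binomial series. The contribution of a core $G$ becomes
\begin{equation}\label{eq:core}
\frac1{|\Aut G|}\prod_i\frac{\Gamma(\chi_i)}4\cdot\CT_{(y_i)}\Big[\prod_i\cA(y_i)^{-\chi_i}\prod_{e=\{i,j\}}Q(y_i,y_j)\Big].
\end{equation}
Setting all $y_i$ equal only adds nonnegative terms. So if $G$ has $E$ edges, the constant term is at most $U_E=\CT[\cA(y)^{-X}Q(y,y)^E]$, with equality for one vertex. The one-vertex core with $E$ loops has $2^EE!$ automorphisms. We shall compare $F_g$ with
\[
\widetilde F_g=\frac{\Gamma(X)}{4\pi}\sum_{E\ge0}\frac{U_E}{2^EE!}=\frac{\Gamma(X)}{4\pi}\CT\big[\cA(y)^{-X}e^{Q(y,y)/2}\big].
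\]

\subsection{Cores with one vertex}
Given real $u_0\in[0,\frac18)$ and $t_0$, put $\delta_0=\frac18-u_0$ and consider the complex polydisc
\begin{equation}\label{eq:poly}
|u-u_0|\le c\,\delta_0,\qquad|t-t_0|\le c/\log(1/\delta_0).
\end{equation}
By the Schwarz lemma, a uniformly bounded holomorphic function is uniformly close to its central value once $c$ is decreased. We use this repeatedly.

\begin{Lemma}\label{lm:poly}
There are $c,\eta>0$, independent of $u_0,t_0$, such that the following hold on \eqref{eq:poly}.

\textup{(a)} $Q(y,y)=-t\log(1-y)+Q_1(y)$, where $Q_1$ is holomorphic and uniformly bounded for $|y|\le\frac54$. Moreover $B=\alpha^{t/2-1}e^{Q_1(1)/2}$.

\textup{(b)} The functions $x'$, $A$, $\alpha$, $B$ are holomorphic and within ten percent of their central values. At the center $A>0$, $\frac12\le\alpha\le\frac32$ and $B\asymp1$.

\textup{(c)} Put $\mathsf a(y)=\cA(y)/A$. The function $y^{-3/2}\mathsf a(y)$ is holomorphic, uniformly bounded and without zeros for $|y|\le1+\eta$. One has $|\mathsf a|\ge1+\eta/4$ on $|y|=1+\eta$, and $\Re(\mathsf a'/\mathsf a)\ge\frac14$ on $[1,1+\eta]$.
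\end{Lemma}
\begin{proof}
By majorization and Proposition~\ref{pr:crit}(b), the functions $\Phi/\Phi(u_0,t_0)$ and $m/u$ are bounded on \eqref{eq:poly}. Both are at least $1$ at the center. So $\Phi$, $m/u$, $D$ and $x'$ stay close to their central values.

(a) Regard $Q(y,y)$ as a function of $u$ and $v=u+\delta y$. At $u=0$ we have $R_0=tk$ and $Jj_b=\sinh(b\sqrt{2v})/b$. Hence
\[
Q=4t\int_0^\infty\frac{\sinh^2(b\sqrt{2v})}{b(e^b-1)}\,db=-t\sum_{j\ge1}\log\Big(1-\frac{8v}{j^2}\Big).
\]
Differentiate the double integral defining $Q$ in $u$, at fixed $v$, using \eqref{eq:du}. The kernel contributes $2(v-u)\Theta(u,v)^2$ and the lower limits contribute $-4\Theta(u,v)$. Therefore
\[
Q(y,y)=-t\sum_{j\ge1}\log\Big(1-\frac{8v}{j^2}\Big)+\int_0^u\big(2(v-w)\Theta(w,v)^2-4\Theta(w,v)\big)\,dw .
\]
Since $1-8v=8\delta(1-y)$, this gives the decomposition and the value of $Q_1(1)$.

Integrate along $[0,u_0]\cup[u_0,u]$, and put $\delta_w=|\frac18-w|$. For $|y|\le\frac54$ we have $|v-w|\le\frac32\delta_w$. By Proposition~\ref{pr:crit}(a), majorization and Cauchy's estimate, $\Theta=O(\delta_w^{-1})$ and $\partial_v\Theta=O(\delta_w^{-2})$. Thus $\partial_yQ_1=O\big(1+\delta_0\int\delta_w^{-2}|dw|\big)=O(1)$. As $Q_1(0)=0$, this proves (a).

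(b) Put $H(a)=-h_u(u+\delta a)/(\delta D)$. It is uniformly bounded for $|a|\le\frac32$. For small $\delta_0$ this follows from \eqref{eq:hint}, Proposition~\ref{pr:crit} and majorization; otherwise it follows from compactness. We have
\[
\cA(y)=2D\delta^{3/2}\int_0^y\frac{H(a)\,da}{\sqrt{2(y-a)}},\qquad
\cA'(y)=2D\delta^{3/2}\int_0^y\frac{H'(a)\,da}{\sqrt{2(y-a)}}.
\]
At the center, $H'$ is concave and decreasing on $[0,1]$, and $H'(0)=1$. By \eqref{eq:h}, $h_u'(v)$ increases with $u$. So for $u\le v<\frac18$ we have $h_u'(v)\le h_v'(v)=-D(v)<0$. It follows that $1-a\le H'(a)\le1$ on $[0,1]$. Hence $A\asymp D\delta^{3/2}$ and $\alpha\ge\frac12$. Also $\alpha\le\frac32$, because $y^{-3/2}\cA$ is nonincreasing. This proves (b).

(c) At the center, $\mathsf a'(1)\ge\frac12$ and $\mathsf a''$ is bounded near $1$. So for a uniform $\eta$ we have $\mathsf a'/\mathsf a\ge\frac13$ on $[1,1+\eta]$ and $\mathsf a(1+\eta)\ge1+\eta/3$. The signs of the coefficients give $|\mathsf a(y)|\ge\mathsf a(|y|)$, and $y^{-3/2}\mathsf a(y)$ decreases for $y>0$. This proves (c) at the center with a margin. Now decrease $c$.
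\end{proof}

By (b) and Proposition~\ref{pr:crit}(b), the image of the disc $|u-u_0|\le c\delta_0$ contains a disc $|x-x_0|\le c'(x_c-x_0)$, on which $u(x)$ is holomorphic. Here $x_0=x(u_0)$.

\begin{Lemma}\label{lm:one}
For real $t$, uniformly in $x_0\in[0,x_c)$ and $|x-x_0|\le c'(x_c-x_0)$,
\[
\widetilde F_g(x)=\frac{\Gamma(X)X^{t/2-1}}{4\pi\Gamma(t/2)}\,B(x)A(x)^{-X}\big(1+O(1/X)\big).
\]
\end{Lemma}
\begin{proof}
Write the constant term as a contour integral. Push the contour to the circle $|y|=1+\eta$ and the two sides of the slit $[1,1+\eta]$. By Lemma~\ref{lm:poly},
\begin{multline}\label{eq:slit}
A^X\CT\big[\cA^{-X}e^{Q/2}\big]\\
=\frac{\sin(\pi t/2)}\pi\int_1^{1+\eta}\frac{e^{Q_1(y)/2}\,dy}{y\,(y-1)^{t/2}\,\mathsf a(y)^X}+O\big((1+\eta/4)^{-X}\big).
\end{multline}
Since $\log\mathsf a(y)=\alpha(y-1)+O((y-1)^2)$, Laplace's method gives
\[
e^{Q_1(1)/2}\,\frac{(\alpha X)^{t/2-1}}{\Gamma(t/2)}\big(1+O(1/X)\big).\qedhere
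\]
\end{proof}

\subsection{Cores with several vertices}
Put $L=\lceil\log^7X\rceil$ and fix a constant $C_*\ge\max(1,C_0)$. Let $\Omega_E$ be the sum of $|\Aut G|^{-1}\prod_iC_*\Gamma(\chi_i)$ over the cores with $E$ edges and at least two vertices.

\begin{Lemma}\label{lm:graphs}
For large $X$,
\[
\Omega_E\le X!\,\frac{(C\log X)^{E+1}}{E!^{1/3}}\quad\text{for all }E,\qquad
\Omega_E\le\frac{CL^5}X\cdot\frac{\Gamma(X)}{2^EE!}\quad\text{for }E\le L .
\]
\end{Lemma}
\begin{proof}
Label the vertices, and label and orient the edges. This gives
\[
\Omega_E\le\frac1{2^EE!}\sum_{r=2}^{E+1}\frac{C_*^r}{r!}\sum_{\boldsymbol\chi,\boldsymbol n}\binom{2E}{n_1,\dots,n_r}\prod_i\Gamma(\chi_i).
\]
Here $\chi_i,n_i\ge1$, $\sum\chi_i=X$, $\sum n_i=2E$, and either $n_i\le\chi_i$ or $n_i=\chi_i+2$.

Let $r_0$ vertices satisfy $n_i=\chi_i+2$. They have $n_i\ge3$, so $r_0\le2E/3$. Multinomial coefficients are nondecreasing in each lower entry, so
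\[
\binom{2E}{n_1,\dots,n_r}\prod_i\Gamma(\chi_i)\le(2E)^{2r_0}\binom X{\chi_1,\dots,\chi_r}\prod_i\Gamma(\chi_i)=\frac{(2E)^{2r_0}X!}{\prod_i\chi_i}.
\]
Also $(2E)^{2r_0}/r!\le(2E)^{r_0}e^{2E}\le C^EE!^{2/3}$. There are at most $4^E$ choices of $(r,\boldsymbol n)$, and $\sum_{\boldsymbol\chi}\prod\chi_i^{-1}\le(1+\log X)^r$. This proves the first bound.

Now let $E\le L$. At the cost of the factor $1/r!$, assume that $\chi_1$ is largest, and put $j=X-\chi_1\ge r-1$.

Suppose that $j\le L^2$. Then $\prod\Gamma(\chi_i)\le\Gamma(X)(2j/X)^j$. There are $2^{j-1}$ choices of $(\chi_2,\dots,\chi_r)$. The vertices $2,\dots,r$ choose their half-edges in at most $(2E+1)^{3j}$ ways, because $n_i\le3\chi_i$. These terms add up to at most $\Gamma(X)\sum_{j\ge1}(CL^5/X)^j$.

Suppose that $j>L^2$. Some subfamily of the $\chi_i$ has sum in $[L^2,X-L^2]$. Hence $\prod\Gamma(\chi_i)\le X!\big/\binom X{L^2}\le X!\,X^{-L^2/2}$. The other factors add up to at most $\sum_r(C_*X)^rr^{2E}\le X^{3L}$. So these terms are negligible.
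\end{proof}

\begin{Proposition}\label{pr:compare}
Let $x,t$ be complex, with $|t|$ in our compact set and $|x|<x_c(|t|)$. Put
\[
Z=\widetilde F_g(|x|,|t|)\,\Big|\frac{D(|x|,|t|)}{D(x,t)}\Big|^X .
\]
For $g\ge g_0$ one has $|\widetilde F_g(x,t)|\le Z$ and $|F_g(x,t)-\widetilde F_g(x,t)|\le X^{-3/4}Z$.
\end{Proposition}
\begin{proof}
Both $F_g$ and $\widetilde F_g$ are $D^{-X}$ times polynomials with nonnegative coefficients in $1/D$, $h_u^{(\ell)}(u)$ and $R_u^{(d,d')}(u,u)$. These variables are the series \eqref{eq:data}, so the first claim follows. For the second, it suffices to bound, at positive $x,t$, the sum of the absolute values of the monomials of $F_g-\widetilde F_g$.

Consider first the terms with $E\le L$. The correlators of the one-vertex core have genus at least $g-L$ and at most $2L$ zeros. By \eqref{eq:C}, these terms contribute $O(L^2/X)\widetilde F_g$. By \eqref{eq:C}, \eqref{eq:core} and Lemma~\ref{lm:graphs}, the other cores contribute $O(L^5/X)\widetilde F_g$.

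For $E>L$, bound the constant term $U_E$ by the value of the series at $y=1-1/X$. There $\cA(y)\ge y^{3/2}A$ and $Q(y,y)\le C\log X$. So all such terms of $F_g$ and $\widetilde F_g$, including those with one vertex, add up to at most
\[
X!\,A^{-X}\sum_{E>L}\frac{(C\log X)^{2E+1}}{E!^{1/3}}\le X!\,A^{-X}2^{-L}.
\]
By Lemma~\ref{lm:one} this is $O(X^{-1})\widetilde F_g$.
\end{proof}

\subsection{Extraction of coefficients}
Near $x=0$ we have $h_u(v)=x-v+\frac12tx^2k(v,0)+O(x^3)$. Also $\int_0^{1/8}k(v,0)(\frac14-2v)^{-1/2}dv=\int_0^\infty\sinh(b/2)(e^b-1)^{-1}db=1$. Hence $A=\frac1{12}(1-8x)^{3/2}-tx^2+O(x^3)$, that is,
\begin{equation}\label{eq:small}
\Lambda=\log12+12x+(48+12t)x^2+O(x^3).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:large}]
Let $0<x_0<x_c$ and $\varepsilon=x_c-x_0$. By Lemma~\ref{lm:poly} and Cauchy's estimates, $|\Lambda_j(x)|\le C|x|\varepsilon^{-j}$ for $j\le3$ and $|x-x_0|\le c\varepsilon$.

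The series $D^X\widetilde F_g$ has nonnegative coefficients, so its logarithm is nondecreasing and convex in $\log x$. Divide by $X$ and let $g\to\infty$. By Lemma~\ref{lm:one}, $\Lambda+\log D$ has the same two properties. Thus $\Lambda_j\ge(x\partial_x)^j(-\log D)>0$ for $j=1,2$. By Lemma~\ref{lm:Delta},
\begin{equation}\label{eq:D}
D\sim C(x_c-x)^\gamma\quad\text{in }\Delta,\qquad\gamma=\kappa/(1+2\kappa).
\end{equation}
Using \eqref{eq:D} near $x_c$ and \eqref{eq:small} near $0$, we obtain
\begin{equation}\label{eq:Lam}
\Lambda_j(x_0)\asymp x_0\,\varepsilon^{-j}\qquad(j=1,2).
\end{equation}
This proves the assertion about $\Lambda_1$.

It suffices to treat sequences along which $n$ is constant or $n\to\infty$. The case $n=0$ follows from Lemma~\ref{lm:one} and Proposition~\ref{pr:compare}. Otherwise let $X\Lambda_1(x_0)=n$, and write
\[
\frac{V_{g,n}(t)}{n!}=\frac1{2\pi x_0^n}\int_{-\pi}^\pi F_g(x_0e^{i\varphi})\,e^{-in\varphi}\,d\varphi .
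\]
If $n$ is constant, then $x_0\sim n/(12X)$. The same two results give $F_g(x_0z)/\widetilde F_g(x_0)\to e^{n(z-1)}$ uniformly on $|z|=1$. The $n$-th coefficient of the limit is $e^{-n}n^n/n!$, and $\Lambda_1/\Lambda_2\to1$. This is the claim.

Let $n\to\infty$. Then $Xx_0\to\infty$. Put $\sigma^2=X\Lambda_2(x_0)\asymp Xx_0/\varepsilon^2$. Choose small constants $x_*,c_1$. Let the \emph{window} be the whole circle if $x_0\le x_*$, and the arc $|\varphi|\le c_1\varepsilon$ otherwise. Lemma~\ref{lm:one} applies in the window. By \eqref{eq:small} in the first case and by Taylor's formula in the second,
\[
X\big(\Re\Lambda(x_0e^{i\varphi})-\Lambda(x_0)\big)\le-c\,\sigma^2\varphi^2 .
\]
At the scale $\varphi\asymp1/\sigma$ the cubic term is $O((Xx_0)^{-1/2})$, and $B$ changes by a factor $1+o(1)$. By dominated convergence, the integral of $\widetilde F_g\,e^{-in\varphi}$ over the window is asymptotic to $\sqrt{2\pi}\,\widetilde F_g(x_0)/\sigma$. Replacing $\widetilde F_g$ by $F_g$ changes it by $O(X^{-3/4}\varepsilon)\widetilde F_g(x_0)$. This is negligible, since $1/\sigma\ge c\varepsilon X^{-1/2}$.

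Outside the window we claim that, for a constant $\gamma'>0$,
\[
|D(x_0e^{i\varphi})|\ge D(x_0)\,(1+|\varphi|/\varepsilon)^{\gamma'} .
\]
For $\varphi\neq0$ we have $|D(x_0e^{i\varphi})|>D(x_0)$, because $1-D$ has positive coefficients at $x^2$ and $x^3$. By compactness this proves the claim when $x_0$ stays away from $x_c$. If $x_0\to x_c$ and $\varphi\to0$, it follows from \eqref{eq:D} and $|x_c-x_0e^{i\varphi}|^2\ge\varepsilon^2+c\varphi^2$. If $x_0\to x_c$ and $\varphi$ stays away from $0$, the ratio $|D(x_0e^{i\varphi})|/D(x_0)$ is of order $\varepsilon^{-\gamma}$. This proves the claim.

By Proposition~\ref{pr:compare}, the integral outside the window is therefore $O(\varepsilon e^{-cX})\widetilde F_g(x_0)$. We conclude that
\begin{equation}\label{eq:saddle}
\frac{V_{g,n}(t)}{n!}\sim\frac{\widetilde F_g(x_0)}{\sqrt{2\pi}\,\sigma\,x_0^n}.
\end{equation}
Stirling's formula and $n/\sigma^2=\Lambda_1/\Lambda_2$ finish the proof.
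\end{proof}

\section{Distribution of the number of cylinders}\label{s:llt}

Choose a graph $\Gamma\in\cG_{g,n}$ with edge lengths at random, with density proportional to $t^{|E(\Gamma)|}$ times the integrand of \eqref{eq:W}. Let $K$ be its number of edges. Then $\mathbb P(K=k)=V_{g,n,k}t^k/V_{g,n}(t)$. Put $\nu=n/X$ and $\partial=t\partial_t$.

\subsection{Discs with three punctures}
The counting argument in the next proof is modeled on Kesten's pattern theorem \cite{Kes}.

\begin{Lemma}\label{lm:sites}
Let $n\to\infty$. Suppose that $g$ is fixed, or that $g\to\infty$ and $\nu$ is bounded below by a positive constant. Then
\[
\operatorname{Var}K\ge cn,\qquad|\E e^{i\theta K}|\le e^{-cn\theta^2}+e^{-cn}\quad(|\theta|\le\pi).
\]
\end{Lemma}
\begin{proof}
Call an edge a \emph{site} if it cuts off a part of genus zero with exactly three legs. For $n\ge7$ these parts are disjoint. Condition on everything outside them, including the lengths of the sites. The parts are then independent. Behind a site of length $b$ there is either no further edge, with weight $b^2/2$, or one edge, with total weight $3\zeta(2)t$.

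Call a site \emph{good} if $1\le b\le2$, and let $\mathcal N$ be the number of good sites. The conditioning gives $\operatorname{Var}K\ge c\,\E\mathcal N$ and $|\E e^{i\theta K}|\le\E e^{-c\theta^2\mathcal N}$. It remains to show that $\mathcal N\ge cn$ outside an event of probability $e^{-cn}$.

Take a graph with $\mathcal N\le j$, choose $j$ legs, and replace each by a good site with its part. The vertex polynomials increase with the lengths, so this multiplies the weight by at least $c^j$. The new graph has $n+2j$ legs and at most $2j$ good sites, so it arises in at most $4^j$ ways. Thus
\[
\binom nj\,c^j\,\mathbb P(\mathcal N\le j)\,\frac{V_{g,n}(t)}{n!}\le4^j\,\frac{V_{g,n+2j}(t)}{(n+2j)!}.
\]
For $1\le j\le n$ the last fraction is at most $nC^jV_{g,n}(t)/n!$. In fixed genus this follows from Theorem~\ref{th:fixed}. Otherwise bound it by $F_g(x_0)x_0^{-n-2j}$ and use \eqref{eq:saddle}, noting that $x_0\ge c$ and $\sigma\le Cn$. Hence $\mathbb P(\mathcal N\le j)\le n(Cj/n)^j$. Take $j$ to be a small multiple of $n$.
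\end{proof}

We have $\operatorname{Var}K=\partial^2\log V_{g,n}(t)$. Strong convexity in $\log t$ passes to pointwise limits. So Theorems~\ref{th:fixed} and~\ref{th:large} give
\begin{equation}\label{eq:convex}
\partial\mu>0,\qquad\partial^2S(\nu,t)>0\quad(0<\nu<\infty).
\end{equation}
The functions $-\log x_c$ and $S$ are nondecreasing in $t$, as limits of such functions. Hence also $\mu>0$ and $\partial S>0$.

\subsection{Proof of Theorem~\ref{th:llt}}
We first show that for every real $z$,
\begin{equation}\label{eq:mgf}
\log\E e^{z(K-M)/\Sigma}\to z^2/2 .
\end{equation}
Put $\tau=z/\Sigma$, so that $\E e^{\tau K}=V_{g,n}(te^\tau)/V_{g,n}(t)$.

In fixed genus Theorem~\ref{th:fixed} gives $\log\E e^{\tau K}=n\log\big(x_c(t)/x_c(te^\tau)\big)+o(1)$. Then \eqref{eq:mgf} follows from Taylor's formula and \eqref{eq:convex}.

Let $g\to\infty$. Passing to a subsequence, assume that $\nu$ converges in $[0,\infty]$. We claim that
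\begin{equation}\label{eq:S}
\partial S\asymp\partial^2S\asymp\frac{\nu^2}{1+\nu},\qquad\partial^3S=O\Big(\frac{\nu^2}{1+\nu}\Big),
\end{equation}
and that the factor $B\sqrt{\Lambda_1/\Lambda_2}$ changes by $1+o(1)$ when $t$ is replaced by $te^\tau$.

Suppose that the limit of $\nu$ is finite. The saddle point is analytic in $(\nu,t)$, including at $\nu=0$, and $\tau\to0$. For a positive limit the claims follow from \eqref{eq:convex}. For the limit $0$, \eqref{eq:small} gives $\partial^jS=t\nu^2/12+O(\nu^3)$ for $j\ge1$.

Suppose that $\nu\to\infty$. Center the polydisc \eqref{eq:poly} at the saddle point. By \eqref{eq:Lam}, $\delta_0^{1+2\kappa(t_0)}\asymp1/\nu$. Integrate $x'$ from $u$ to $u_0$ and then along $[u_0,\frac18)$. By Lemma~\ref{lm:poly} and Proposition~\ref{pr:crit}(b), this gives $x_c(t)-x(u,t)=O(1/\nu)$ on the polydisc. So the holomorphic function
\[
\Xi(u,t)=-\log\frac{A(u,t)}{A(u_0,t_0)}+\nu\log\frac{x_c(t)}{x(u,t)}
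\]
is uniformly bounded there. At the center $\partial_u\Xi=0$, and $\delta_0^2\,\partial_u^2\Xi\asymp1$ by \eqref{eq:Lam}. By the implicit function theorem, the critical point persists for $|t-t_0|\le c/\log\nu$, with a bounded holomorphic critical value. This value is $S+\nu\log x_c$ up to a constant. Cauchy's estimates give
\[
\partial^jS=\nu\,\partial^{j-1}\mu+O(\log^j\nu)\qquad(j=1,2,3),
\]
which proves \eqref{eq:S}. Likewise, the logarithm of $B\sqrt{\Lambda_1/\Lambda_2}$ varies by $O(1)$ on a smaller polydisc. So it changes by $O(|\tau|\log\nu)=O(n^{-1/2}\log\nu)=o(1)$. This proves the claims.

Now \eqref{eq:S} gives the stated orders of $M$ and $\Sigma^2$, and Theorem~\ref{th:large} gives
\[
\log\E e^{\tau K}=X\big(S(\nu,te^\tau)-S(\nu,t)\big)+\tfrac t2(e^\tau-1)\log X+o(1).
\]
Taylor's formula yields \eqref{eq:mgf}. Thus $(K-M)/\Sigma$ converges in law to a standard normal variable.

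By Fourier inversion, the local theorem follows once we know that
\begin{equation}\label{eq:char}
|\E e^{i\theta K}|\le Ce^{-c\Sigma^2\theta^2}+r(\theta),\qquad\int_{-\pi}^\pi r(\theta)\,d\theta=o(1/\Sigma).
\end{equation}
Lemma~\ref{lm:sites} gives this unless $g\to\infty$ and $\nu\to0$. In that case the saddle point $x_0\asymp\nu$ tends to $0$, and $\Sigma^2\asymp Xx_0^2+\log X$. By Theorem~\ref{th:large}, $V_{g,n}(t)/n!\asymp\widetilde F_g(x_0,t)\,x_0^{-n}/(1+\sqrt n)$. So, with $x=x_0e^{i\varphi}$ and $t'=te^{i\theta}$,
\[
|\E e^{i\theta K}|\le C(1+\sqrt n)\int_{-\pi}^\pi\frac{|F_g(x,t')|}{\widetilde F_g(x_0,t)}\,d\varphi .
\]
Uniformly in $\theta$, the function $Q_1$ is bounded and $y^{-3/2}\mathsf a(y)\to1$. So \eqref{eq:slit} holds at $(x,t')$ and gives
\[
|\widetilde F_g(x,t')|\le C\,\Gamma(X)\,X^{\Re t'/2-1}\,|A(x,t')|^{-X}.
\]
The series \eqref{eq:small} has real coefficients, so
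\[
\Re\Lambda(x,t')-\Lambda(x_0,t)\le-c\,(x_0\varphi^2+x_0^2\theta^2).
\]
Integrating in $\varphi$, we see that $\widetilde F_g$ contributes at most $Ce^{-c\Sigma^2\theta^2}$.

Let $r(\theta)$ be the contribution of $F_g-\widetilde F_g$. The term $tx^2$ of $1-D$ gives
\[
|D(x,t')|\ge D(x_0,t)+cx_0^2\big(1-\cos(2\varphi+\theta)\big).
\]
By Proposition~\ref{pr:compare},
\[
\Sigma\int_{-\pi}^\pi r(\theta)\,d\theta\le C\,\Sigma\,X^{-3/4}\,\frac{1+\sqrt n}{1+x_0\sqrt X}\le CX^{-1/4}\sqrt{\log X}\to0 .
\]
This proves \eqref{eq:char} and Theorem~\ref{th:llt}.\qed

\end{document}
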